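\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Counting periodic orbits with low energy]{Counting Periodic Orbits with Low Energy:\\ Resonances and the Sum of Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


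\begin{abstract}
Let $H$ be a Hamiltonian with a Morse--Bott minimum along a closed symplectic submanifold $M$ of codimension $2n$. We prove that every sufficiently low non-degenerate energy level carries at least $n\,\SB(M)$ prime periodic orbits, where $\SB(M)$ is the sum of the rational Betti numbers. We assume nothing about the resonances of the linearized flow or about the topology of $M$. For symplectic magnetic fields, this proves a conjecture made by Ginzburg and Kerman in 1999. The bound is sharp. It is a special case of an estimate that holds for every closed Morse--Bott minimum, and hence for every magnetic field, in terms of the homology of a space of symplectic two-planes.

The proof starts from the method of Assenza, Benedetti and Macarini, who restrict the action to short loops and blow it up at zero energy. The new difficulty is to tell prime orbits from iterates when the resonances change along $M$. We resolve it in three steps: (i) we blow up the action functional for all bounded periods at once; (ii) we apply Borel's fixed point inequality to a second circle action, which preserves only the limit functional; (iii) we move all the homology of the first Fourier mode into one short window of periods.
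\end{abstract}

\maketitle

\tableofcontents

\section{Hamiltonian Flows near a Minimum}\label{s:one}

A Hamiltonian flow near a non-degenerate minimum point in $\R^{2n}$ has at least $n$ periodic orbits on each low energy level \cite{Wei,Mos}. When the minimum is a manifold, its topology should force further orbits. This paper determines how many, for levels whose orbits are non-degenerate.

\subsection{The Setting}
Let $(W,\omega)$ be a symplectic manifold and let $H\colon W\to[0,\infty)$ be smooth. We assume that $M:=H^{-1}(0)$ is a closed connected submanifold and that the Hessian of $H$ is positive definite on its normal bundle. We then say that $M$ is a \emph{Morse--Bott minimum}. We replace $W$ by a small tubular neighborhood of $M$, so that
\[
\Sigma_\eps:=\big\{H=\tfrac12\eps^2\big\}
\]
is a compact regular level for all small $\eps>0$. The Hamiltonian vector field is defined by $\omega(X_H,\cdot)=-\dd H$.

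For $q\in M$, the non-zero eigenvalues of the linearization of $X_H$ at $q$ have the form $\pm ib_j(q)$ with $b_j(q)>0$. We call the numbers $b_j(q)$ the \emph{frequencies}. If $M$ is symplectic of codimension $2n$, there are $n$ of them at every point.

\subsection{Magnetic Geodesics}
The main example is given by a closed connected Riemannian manifold $(Q,g)$ with a closed two-form $\beta$. We put
\[
W=T^*Q,\qquad \omega=\dd p\wedge\dd q-\pi^*\beta,\qquad H(q,p)=\tfrac12|p|^2.
\]
The orbits on $\Sigma_\eps$ project to the magnetic geodesics of speed $\eps$, that is, to the trajectories of a charged particle in the field $\beta$. The minimum is the zero section, and it is a symplectic submanifold exactly when $\beta$ is symplectic.

\subsection{Periodic Orbits}
A \emph{periodic orbit} is a solution together with one of its periods $T>0$, taken up to time shift. It is \emph{prime} if $T$ is the minimal period, and an \emph{iterate} otherwise. It is \emph{non-degenerate} if $1$ is not an eigenvalue of the linearized return map in $\Sigma_\eps$ after time $T$.

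\begin{dfn}
The level $\Sigma_\eps$ is \emph{$T_0$-non-degenerate} if all its periodic orbits of period at most $T_0$, iterates included, are non-degenerate.
\end{dfn}

Homology has rational coefficients throughout. We write $\SB(Y):=\dim H_*(Y)\in\N\cup\{0,\infty\}$, and $\CL(Y)$ denotes the cup-length. The following conjecture is stated in \cite[Section 2]{GK}. It extends to higher dimension a problem of Arnold \cite{Arn}.

\begin{conj*}[Ginzburg--Kerman]
Let $\beta$ be a symplectic form on a closed Riemannian manifold $Q$ of dimension $2n$. Then every sufficiently low energy level whose periodic orbits are non-degenerate carries at least $n\,\SB(Q)$ of them.
\end{conj*}

\section{Multiplicity with Low Energy: State of the Art}

\subsection{Constant Resonances}
When $Q$ is a surface, the conjecture is a theorem of Arnold \cite{Arn} and Ginzburg \cite{Gin}. Ginzburg and Kerman \cite{GK} treated symplectic minima for which all the frequencies agree at each point. In the magnetic case they obtained $\SB(Q)$ orbits on non-degenerate levels.

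Kerman \cite{Ker}, building on Bottkol \cite{Bot}, allowed distinct frequencies under a global resonance condition: each relation $b_i=kb_j$ with $k\in\N$ must hold either everywhere on $M$ or nowhere. He found $c\,\CL(M)+n$ orbits, where $c$ is the number of resonance classes, without assuming non-degeneracy. He also suggested that the true bound might be $n(\CL(M)+1)$.

In all these works, the linearized flow has closed manifolds of periodic orbits. The nonlinear problem then reduces to counting the critical circles of functions on those manifolds.

\subsection{Varying Resonances}
In general, the ratios of the frequencies vary along $M$ and the frequencies may cross, so there are no such manifolds. As Ginzburg and G\"urel point out \cite[Section 1.4]{GG}, it is then unclear even which orbits should be counted.

The published results in this generality give one orbit. For symplectic minima, it was found on every low level by Ginzburg--G\"urel \cite{GG} and Usher \cite{Ush}, under topological hypotheses which in \cite{Ush} include all symplectic magnetic fields. Assenza \cite{Ass} found it for nowhere vanishing magnetic fields. Assenza, Benedetti and Macarini \cite{ABM} recently found it for every non-zero field, and showed that it lies near the maximum of the largest frequency. We refer to \cite{BBS} for a recent account of the symplectic case. We know of no earlier proof of the conjecture for an arbitrary metric on any manifold of dimension at least four.

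\section{Main Results of the Paper}\label{s:results}

\subsection{The Space of Symplectic Planes}
Let $TM^\omega\subset TW|_M$ be the symplectic orthogonal of $TM$.

\begin{dfn}
We denote by $\mathcal G$ the space of pairs $(q,\Pi)$, where $q\in M$ and $\Pi\subset T_qM^\omega$ is a two-dimensional subspace on which $\omega$ does not vanish.
\end{dfn}

This is an open subset of a Grassmann bundle over $M$, and it does not depend on $H$. It is empty exactly when $M$ is coisotropic.

\subsection{The Statements}

\begin{mainthm}\label{t:A}
Let $M$ be a Morse--Bott minimum of $H$, and let $s\leq\SB(\mathcal G)$ be an integer. There exist $T_0>0$ and $\eps_0>0$ such that every $T_0$-non-degenerate level $\Sigma_\eps$ with $\eps\in(0,\eps_0)$ carries at least $s$ prime periodic orbits of period at most $T_0$.
\end{mainthm}

These orbits have length $O(\eps)$, so they are contractible in $W$. A level without orbits of period at most $T_0$ is $T_0$-non-degenerate. Hence, if $\mathcal G\neq\varnothing$, the theorem also gives one orbit on every low level.

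\begin{maincor}\label{c:B}
Suppose that $\omega$ has constant rank $2n$ on $TM^\omega$, as happens when $M$ is symplectic of codimension $2n$. Then Theorem \ref{t:A} holds with
\[
s=n\,\SB(M).
\]
\end{maincor}

\begin{maincor}\label{c:C}
Let $\beta$ be a closed two-form on a closed connected Riemannian manifold $Q$, and let $\mathcal G_\beta$ be the space of tangent two-planes on which $\beta$ does not vanish. For every integer $s\leq\SB(\mathcal G_\beta)$ there exist $T_0,\eps_0>0$ with the following property. If $\eps\in(0,\eps_0)$ and $\Sigma_\eps$ is $T_0$-non-degenerate, then there are at least $s$ prime contractible periodic magnetic geodesics of speed $\eps$ and length at most $T_0\eps$.

If $\beta$ has constant rank $2n$, then $\SB(\mathcal G_\beta)=n\,\SB(Q)$. In particular, the Ginzburg--Kerman conjecture holds.
\end{maincor}

For example, every metric and every symplectic form on the torus $\mathbb T^{2n}$ give at least $n4^n$ orbits on each low non-degenerate level. The next result shows that the bound in Corollary \ref{c:B} cannot be raised, and that non-degeneracy cannot be omitted.

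\begin{mainthm}\label{t:D}
Let $M$ be a closed connected symplectic manifold and let $W=M\times\C^n$.
\begin{enumerate}[(i)]
\item Suppose that $M$ has a Hamiltonian circle action with isolated fixed points. Then there is a Hamiltonian with Morse--Bott minimum $M\times0$ such that, for all but countably many $\eps$, the level $\Sigma_\eps$ has exactly $n\,\SB(M)$ prime periodic orbits. These orbits and their iterates are non-degenerate.
\item For any $M$, there is a Hamiltonian with Morse--Bott minimum $M\times0$ such that, for every $T_0$, all sufficiently low levels have at most $\dim M+2n-1$ prime periodic orbits of period at most $T_0$.
\end{enumerate}
\end{mainthm}

For $M=\mathbb T^2$ and $n=2$, part (ii) gives at most $5$ orbits, while $n(\CL(M)+1)=6$ and $n\,\SB(M)=8$. Thus Kerman's suggested bound fails for orbits of bounded period. We do not decide whether it holds when orbits of all periods are counted.

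\subsection{From Planes to Frequencies}\label{ss:freq}
We deduce Theorem \ref{t:A} from a finer statement, which involves the frequencies. By the Morse--Bott lemma, $H$ is half the square of a Euclidean norm on the normal bundle of $M$. We embed this bundle isometrically into a trivial one. This gives a smooth map
\begin{equation}\label{e:h}
h=(h_1,\ldots,h_d)\colon W\to\R^d,\qquad H=\tfrac12|h|^2,\qquad \ker\dd_qh=T_qM\quad\forall\,q\in M.
\end{equation}
For $q\in M$, define linear maps
\[
D_q:=\dd_qh\colon T_qW\to\R^d,\qquad X_q\colon\R^d\to T_qW,\quad X_qy:=\sum_{a=1}^dy_aX_{h_a}(q).
\]
They satisfy
\begin{equation}\label{e:DX}
\omega(\xi,X_qy)=\langle y,D_q\xi\rangle,\qquad \operatorname{im}X_q=T_qM^\omega.
\end{equation}
Therefore $D_qX_q$ is antisymmetric, and
\[
A_q:=-iD_qX_q\colon\C^d\to\C^d
\]
is Hermitian, with spectrum symmetric about zero. The linearization of $X_H$ at $q$ is $X_qD_q$, so the positive eigenvalues of $A_q$ are the frequencies. We define
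\[
R\colon P:=M\times\C P^{d-1}\to\R,\qquad R(q,[z]):=\frac{\langle A_qz,z\rangle}{|z|^2},\qquad P^\gamma:=\{R\geq\gamma\}.
\]

\begin{mainthm}\label{t:E}
Let $0<\gamma_0<\dots<\gamma_l$ be regular values of $R$. Then the conclusion of Theorem \ref{t:A} holds with
\[
s=\sum_{j=1}^l\dim H_*\big(P^{\gamma_{j-1}},P^{\gamma_j}\big).
\]
\end{mainthm}

\section{Theorem \ref{t:E}: Setting and Sketch of Proof}

We write the period of an orbit as $2\pi\tau$. If an orbit of the linearized flow at $q$ has frequency $b_j(q)$ and turns $k$ times, then $\tau=k/b_j(q)$. When the frequencies vary, the ranges of these functions overlap and their graphs cross. Morse theory then produces many critical points, but a single prime orbit could account for several of them. Our task is to find a short interval of values of $\tau$, in which each prime orbit appears at most once, that still contains $s$ critical circles.

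\subsection{First Ingredient: Short Loops and the Blow-up}
We take three ideas from \cite{ABM}. The action is restricted to short loops, where it is single-valued. The period is eliminated, which leaves a norm minus a flux. Finally, a blow-up at zero energy leads to the linearized flow, and the value of the action identifies the limit period.

In \cite{ABM}, the blow-up is applied to one sequence of minimax orbits. Here we apply it to the functional itself. To handle a general Hamiltonian, we add a dual variable in the spirit of Clarke and Ekeland \cite{CE}. A Lyapunov--Schmidt reduction, as in \cite{Mos,FR}, then replaces the deformation arguments of \cite{ABM}. It yields functions $F_\eps$ on a finite-dimensional manifold, which converge to $1/\Phi$, where
\[
\Phi(q,z_1,\ldots,z_K)=\sum_{k=1}^K\frac1k\langle A_qz_k,z_k\rangle,\qquad \sum_{k=1}^K|z_k|^2=1.
\]
The $z_k$ are Fourier coefficients, and the critical values of $F_\eps$ approximate the values of $\tau$.

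\subsection{Second Ingredient: A Symmetry of the Limit}
Time shifts act by $z_k\mapsto e^{ik\theta}z_k$ and preserve every $F_\eps$. The limit $\Phi$ is also invariant under
\[
z_k\mapsto e^{i\theta}z_k.
\]
Modulo time shifts, this second action fixes exactly the loops with a single Fourier mode. These form $K$ copies of $P$, and $\Phi=R/k$ on the $k$-th copy. By Borel's inequality, the homology of any window of values is at least the sum of the homologies of the corresponding windows in these copies. Thus resonances between different modes cannot lower the count. The symmetry is broken for $\eps>0$, but the homology of the window persists.

Related inequalities, for finite cyclic groups of time shifts, are used to count periodic orbits in \cite{She,CGG}. The action used here is not a time shift.

\subsection{Third Ingredient: A Common Window}
Suppose that the number of prime orbits stays bounded as $\eps\to0$. The inequality for $k=1$ shows that the homology of $P^{1/t}$ jumps only at a discrete set of values $t$. We choose a large number $\theta$ that is close to a multiple $k_tt$ of each relevant $t$. A short window around $\theta$ then sees the jump at $t$ in the $k_t$-th copy of $P$, for all these $t$ simultaneously. The use of common multiples of periods goes back to Weinstein \cite{Wei}, and approximate common multiples appear in the work of Long and Zhu \cite{LZ}.

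\section*{Structure of the Paper}
In Section \ref{s:planes}, we derive Theorem \ref{t:A} and its corollaries from Theorem \ref{t:E}.

In Section \ref{s:critical}, we define the action on short loops, blow it up, and reduce it to finite dimension.

In Section \ref{s:circle}, we use the second circle action to count orbits, iterates included, in a given window.

In Section \ref{s:window}, we choose the window and prove Theorem \ref{t:E}.

Section \ref{s:examples} contains the examples of Theorem \ref{t:D}.

\section{From Theorem \ref{t:E} to Theorem \ref{t:A}}\label{s:planes}

\subsection{The Positive Set of $R$}
Let $P_+:=\{R>0\}$.

\begin{lem}\label{l:planes}
The spaces $P_+$ and $\mathcal G$ are homotopy equivalent. If $\omega$ has constant rank $2n$ on $TM^\omega$, then $\SB(P_+)=n\,\SB(M)$.
\end{lem}

\begin{proof}
For $z=u+iv$ with $u,v\in\R^d$, formula \eqref{e:DX} gives
\[
\langle A_qz,z\rangle=2\langle u,D_qX_qv\rangle=2\,\omega(X_qv,X_qu).
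\]
Hence $(q,[z])\mapsto\big(q,\operatorname{span}(X_qu,X_qv)\big)$ maps $P_+$ to $\mathcal G$. Since $X$ is a surjective bundle map onto $TM^\omega$, this map is a fiber bundle. Its fiber is the quotient by $\C^*$ of the set of $z$ for which $(X_qv,X_qu)$ is a positive basis of a given plane. This quotient is an affine bundle over the disc $\mathrm{GL}^+(2,\R)/\C^*$, so it is contractible. The first claim follows.

By \eqref{e:DX}, the rank of $A_q$ is the rank of $\omega$ on $T_qM^\omega$. If this rank is always $2n$, the positive eigenspaces of $A$ form a complex vector bundle $E\to M$ of rank $n$. Scaling the component of $z$ orthogonal to $E$ down to zero does not decrease $\langle A_qz,z\rangle$. Thus $P_+$ deformation retracts onto the projective bundle of $E$, and the Leray--Hirsch theorem gives the second claim.
\end{proof}

\subsection{The Proofs of Theorem \ref{t:A} and of Its Corollaries}
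Let $s\leq\SB(\mathcal G)=\SB(P_+)$. Every compact subset of $P_+$ lies in some $P^\gamma$ with $\gamma>0$. So there is a regular value $\gamma_0>0$ with $\SB(P^{\gamma_0})\geq s$. Theorem \ref{t:A} follows from Theorem \ref{t:E} with $l=1$ and $\gamma_1>\max\{\gamma_0,\max R\}$. Corollary \ref{c:B} then follows from Lemma \ref{l:planes}.

In the magnetic case, $T_{(q,0)}W=T_qQ\oplus T_q^*Q$ and
\[
\omega\big((u,p),(u',p')\big)=p(u')-p'(u)-\beta(u,u').
\]
The symplectic orthogonal of the zero section is therefore $\{(u,\beta(u,\cdot))\ |\ u\in T_qQ\}$, and on it $\omega$ equals $\beta(u,u')$. Hence $\mathcal G\cong\mathcal G_\beta$, which proves Corollary \ref{c:C}.\hfill\qed

\section{Periodic Orbits as Critical Points}\label{s:critical}

\subsection{The Restricted Action Functional}
Let $S^1:=\R/2\pi\Z$. We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the $L^2$-product and the $L^2$-norm for the probability measure $\dd s/2\pi$ on $S^1$. Fix a Riemannian metric on $W$. A loop $x\in H^1(S^1,W)$ is \emph{short} if it lies in a ball centered on $M$, of a fixed radius much smaller than the convexity radius. For such a loop, let
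\[
\mathcal B(x):=\frac1{2\pi}\int_{\mathbb D}\hat x^*\omega,
\]
where $\hat x$ is a capping disc in that ball. This does not depend on the choices, and
\[
\dd_x\mathcal B[\delta x]=\frac1{2\pi}\int_{S^1}\omega(\delta x,x')\,\dd s.
\]
For $\eps>0$, a short loop $x$ and a non-zero $y\in L^2(S^1,\R^d)$, we define
\begin{equation}\label{e:S}
\mathcal S_\eps(x,y):=\|y\|-\frac1\eps(y,h\circ x)+\frac1{\eps^2}\mathcal B(x).
\end{equation}
This functional is smooth and invariant under time shifts.

\begin{lem}\label{l:crit}
Let $(x,y)$ be a critical point of $\mathcal S_\eps$ and let $\tau:=\|y\|$. Then $t\mapsto x(t/\tau)$ is a periodic orbit on $\Sigma_\eps$ of period $2\pi\tau$, and $y=\tau h(x)/\eps$. If this orbit is non-degenerate, the kernel of the Hessian of $\mathcal S_\eps$ at $(x,y)$ has dimension at most one.
\end{lem}

\begin{proof}
The critical point equations are
\begin{equation}\label{e:EL}
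x'=\eps\sum_{a=1}^dy_aX_{h_a}(x),\qquad h(x)=\eps\frac{y}{\|y\|}.
\end{equation}
They imply
\begin{equation}\label{e:EL2}
\eps y=\tau h(x),\qquad x'=\tau X_H(x),\qquad \|h\circ x\|^2=\eps^2.
\end{equation}
Since $H$ is constant along $x$, the last equation says that $H(x)=\frac12\eps^2$.

An element $(\delta x,\delta y)$ of the kernel solves the linearization of \eqref{e:EL}. Together with $\delta\tau:=(y,\delta y)/\tau$, it therefore solves the linearization of \eqref{e:EL2}. The second linearized equation shows that $\dd H[\delta x]$ is constant, and the third shows that this constant is zero. If $\varphi$ denotes the time-$2\pi\tau$ map of $X_H$, periodicity gives
\[
\delta x(0)=\dd\varphi[\delta x(0)]+2\pi\,\delta\tau\,X_H(x(0)).
\]
By non-degeneracy, $\delta x(0)$ is a multiple of $X_H(x(0))$. Hence $\delta\tau=0$ and $\delta x$ is a multiple of $x'$. The first linearized equation then determines $\delta y$.
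\end{proof}

\subsection{The Blow-up}
Let $N_q\subset T_qW$ be the orthogonal complement of $T_qM$. We indicate Fourier coefficients by subscripts, so that $\xi_0$ is the mean of a loop $\xi$. Put
\[
\mathcal H_q:=\big\{\xi\in H^1(S^1,T_qW)\ \big|\ \xi_0\in N_q\big\}.
\]

\begin{lem}\label{l:chart}
Let $C>0$. For all small $\eps>0$, the map $(q,\xi)\mapsto\exp_q(\eps\xi)$ is a diffeomorphism from the set $\{q\in M,\ \xi\in\mathcal H_q,\ \|\xi\|_{H^1}<C\}$ onto an open set of short loops.
\end{lem}

\begin{proof}
For a loop $x$, consider the following equation for $q\in M$:
\[
\mathrm{pr}_{T_qM}\,\frac1{2\pi}\int_{S^1}\exp_q^{-1}(x(s))\,\dd s=0.
\]
If $x$ is the constant loop at $p\in M$, then $q=p$ is a solution, and the derivative in $q$ there is $-\mathrm{id}$. We apply the implicit function theorem, uniformly in $p$ since $M$ is compact. Every loop that is uniformly close to a point of $M$ has a unique nearby solution $q(x)$, which depends smoothly on $x$. The inverse of our map is $x\mapsto\big(q(x),\eps^{-1}\exp_{q(x)}^{-1}x\big)$.
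\end{proof}

Write $h^q:=h\circ\exp_q$ and $\omega^q:=\exp_q^*\omega$. We use $h^q(0)=0$ and the capping disc $(t,s)\mapsto t\eps\xi(s)$. In the coordinates of Lemma \ref{l:chart}, the functional becomes
\begin{equation}\label{e:blow}
\mathcal S_\eps(q,\xi,y)=\|y\|-\int_0^1\big(y,\dd_{t\eps\xi}h^q[\xi]\big)\,\dd t+\frac1{2\pi}\int_0^1\int_{S^1}t\,\omega^q_{t\eps\xi}(\xi,\xi')\,\dd s\,\dd t.
\end{equation}
This expression is smooth in all the variables, also across $\eps=0$, where it equals
\begin{equation}\label{e:S0}
\mathcal S_0(q,\xi,y)=\|y\|-(y,D_q\xi)+\frac1{4\pi}\int_{S^1}\omega_q(\xi,\xi')\,\dd s.
\end{equation}
The partial derivatives of \eqref{e:blow} in $\xi$ and in $y$ are represented, through the $L^2$-product, by
\begin{equation}\label{e:grad}
\omega^q_{\eps\xi}(\,\cdot\,,\xi')-\big\langle y,\dd_{\eps\xi}h^q[\,\cdot\,]\big\rangle,\qquad\qquad \frac y{\|y\|}-\int_0^1\dd_{t\eps\xi}h^q[\xi]\,\dd t.
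\end{equation}
Composition with a smooth function is a smooth map on $H^1$, and multiplication $H^1\times L^2\to L^2$ is continuous. Hence both expressions are smooth $L^2$-valued functions of $\eps$, $q$, $\xi\in H^1$ and $y\in L^2\setminus0$.

\subsection{The Reduction to Finite Dimension}
Fix $\tau_*>0$ and an integer $K\geq1$ with
\begin{equation}\label{e:K}
K\geq\tau_*\max R.
\end{equation}
Note that $\max R=\max_q|A_q|$, because the spectrum of $A_q$ is symmetric. Let
\[
Z:=M\times\Big\{z=(z_1,\ldots,z_K)\in(\C^d)^K\ \Big|\ \sum_k|z_k|^2=1\Big\},\qquad \Phi(q,z):=\sum_{k=1}^K\frac1k\langle A_qz_k,z_k\rangle.
\]
We identify $z$ with the real loop $\sqrt2\,\mathrm{Re}\sum_kz_ke^{iks}$, which has norm one. Time shifts then act on $Z$ by $z_k\mapsto e^{ik\theta}z_k$, and all stabilizers are finite. We set
\[
\mathcal D:=\{\Phi\geq1/\tau_*\}\subset Z.
\]

\begin{prop}\label{p:reduction}
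There is a smooth family of functions $F_\eps$, defined for small $|\eps|$ on a fixed invariant neighborhood of $\mathcal D$ and invariant under time shifts, such that $F_0=1/\Phi$. Moreover, there is $C>0$ such that the following holds for all small $\eps>0$.
\begin{enumerate}[(i)]
\item Every critical circle of $F_\eps$ in $\mathcal D$, with critical value $c$, determines a periodic orbit on $\Sigma_\eps$ of period $2\pi\tau$, where $|\tau-c|\leq C\eps$.
\item Distinct critical circles determine distinct periodic orbits.
\item If the orbit is non-degenerate, then the circle is a non-degenerate critical manifold.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal W\subset L^2(S^1,\R^d)$ be the closed subspace spanned by the Fourier modes with $k=0$ or $|k|>K$. Every $y\notin\mathcal W$ can be written uniquely as
\[
y=rz+w,\qquad r>0,\quad w\in\mathcal W,
\]
with $z$ as above. We regard $(q,z)\in Z$ as the base variable and $(\xi,w,r)$ as the fiber variable. Our aim is to solve the equation that the fiber derivative of $\mathcal S_\eps$ vanishes.

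We start with $\eps=0$. By \eqref{e:DX} and \eqref{e:grad}, the equation consists of
\begin{equation}\label{e:fiber}
\xi'=X_q(y-y_0),\qquad \mathrm{pr}_{\operatorname{im}D_q}w_0=0,\qquad \frac w{\|y\|}=\mathrm{pr}_{\mathcal W}D_q\xi,\qquad \frac r{\|y\|}=(z,D_q\xi).
\end{equation}
The first two equations come from the variations of $\xi$ with zero mean and from the constant variations in $N_q$, respectively.

Differentiation is an isomorphism from $H^1$-loops with zero mean to $L^2$-loops with zero mean. So the first equation determines $\xi-\xi_0$, and the same holds for its inhomogeneous linearization. It gives $D_q(\xi-\xi_0)=G_qy$, where
\[
(G_qy)_0=0,\qquad (G_qy)_k=\frac1kA_qy_k\quad\forall\,k\neq0.
\]
The operator $G_q$ preserves $\mathcal W$ and $\mathcal W^\perp$, and $(z,G_qz)=\Phi(q,z)$. Hence the remaining equations are
\begin{equation}\label{e:fiber2}
\mathrm{pr}_{\operatorname{im}D_q}w_0=0,\qquad \frac w{\|y\|}-G_qw-D_q\xi_0=0,\qquad \frac r{\|y\|}-r\Phi=0.
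\end{equation}
They have the solution
\[
\xi_0=0,\qquad w=0,\qquad r=1/\Phi.
\]
At this solution, \eqref{e:DX} and \eqref{e:S0} give $\mathcal S_0=r-\frac12r^2\Phi=1/(2\Phi)$.

Since $\|y\|^2=r^2+\|w\|^2$, the linearization of \eqref{e:fiber2} at this solution is
\[
(\delta\xi_0,\delta w,\delta r)\longmapsto\big(\mathrm{pr}_{\operatorname{im}D_q}\delta w_0,\ (\Phi-G_q)\delta w-D_q\delta\xi_0,\ -\Phi\,\delta r\big).
\]
We check that it is an isomorphism for $(q,z)\in\mathcal D$. This is clear for the last component. On the modes with $|k|>K$, the norm of $G_q$ is at most $\max R/(K+1)$, which is smaller than $1/\tau_*\leq\Phi$ by \eqref{e:K}. On the constant mode we have the map
\[
N_q\times\R^d\to\operatorname{im}D_q\times\R^d,\qquad(\delta\xi_0,\delta w_0)\mapsto\big(\mathrm{pr}_{\operatorname{im}D_q}\delta w_0,\ \Phi\,\delta w_0-D_q\delta\xi_0\big).
\]
It is bijective because $D_q\colon N_q\to\operatorname{im}D_q$ is.

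We now apply the implicit function theorem, using the smoothness of \eqref{e:grad} and the compactness of $\mathcal D$. For small $|\eps|$, and for $(q,z)$ in a neighborhood of $\mathcal D$, the fiber equation has a unique solution near the one just found. It depends smoothly on $(\eps,q,z)$, and by uniqueness it is equivariant under time shifts. Let $\iota_\eps(q,z)=(q,\xi,y)$ be the resulting section, and define
\[
F_\eps:=2\,\mathcal S_\eps\circ\iota_\eps.
\]
Then $F_0=1/\Phi$. Uniformly on $\mathcal D$, the loop $\xi$ is bounded in $H^1$, and
\begin{equation}\label{e:close}
F_\eps=1/\Phi+O(\eps),\qquad \|y\|=1/\Phi+O(\eps).
\end{equation}

Let $\eps>0$ be small. The fiber derivative of $\mathcal S_\eps$ vanishes along the section. Hence $\iota_\eps$ sends critical points of $F_\eps$ to critical points of \eqref{e:blow}, which are critical points of \eqref{e:S} by Lemma \ref{l:chart}. Property (i) follows from Lemma \ref{l:crit} and \eqref{e:close}.

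For (ii), a periodic orbit determines $\tau$, and it determines $x$ up to time shift. The loop $x$ determines $q$ by Lemma \ref{l:chart}. It also determines $y=\tau h(x)/\eps$, and hence $z$.

For (iii), we differentiate the fiber equation along the section. This shows that, at a critical point, the image of $\dd\iota_\eps$ is orthogonal to the fiber with respect to the Hessian of $\mathcal S_\eps$. The image and the fiber together span the tangent space. So $\dd\iota_\eps$ embeds the kernel of the Hessian of $F_\eps$ into the kernel of the Hessian of $\mathcal S_\eps$. By Lemma \ref{l:crit}, the former kernel is the tangent line to the circle.
\end{proof}

\section{The Second Circle Action}\label{s:circle}

\subsection{Borel's Inequality}
We use the following classical fact, see \cite[Chapter III, Section 10]{Bre}.

\begin{lem}\label{l:borel}
Let $(Y,Y')$ be a finite $\mathbb T$-CW pair, where $\mathbb T$ is a circle group. Then the fixed point sets satisfy
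\[
\dim H_*\big(Y^{\mathbb T},(Y')^{\mathbb T}\big)\leq\dim H_*(Y,Y').
\]
\end{lem}

\begin{proof}
The equivariant cohomology $L:=H^*_{\mathbb T}(Y,Y')$ is a finitely generated graded $\Q[u]$-module. By the localization theorem, its rank is the left-hand side. The rank is at most $\dim L/uL$, and the Gysin sequence embeds $L/uL$ into $H^*(Y,Y')$.
\end{proof}

\subsection{Counting Orbits in a Window}

\begin{dfn}
A number $a>0$ is \emph{good} if $k/a$ is a regular value of $R$ for every $k\in\N$. For good numbers $a<b$, we put
\[
d(a,b):=\dim H_*\big(P^{1/b},P^{1/a}\big)<\infty.
\]
\end{dfn}

The critical values of $R$ form a compact null set, and for bounded $a$ only finitely many $k$ satisfy $k/a\leq\max R$. So the good numbers form an open dense subset of $(0,\infty)$. If $a$ is good, then so is $a/k$. The function $d$ is locally constant. For good $a<b<c$, the exact sequence of a triple gives $d(a,c)\leq d(a,b)+d(b,c)$, with equality if one of the two summands vanishes.

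\begin{prop}\label{p:window}
Let $a<b$ be good. For all small $\eps>0$, if $\Sigma_\eps$ is $2\pi b$-non-degenerate, then it carries at least
\[
\sum_{k\geq1}d(a/k,b/k)
\]
periodic orbits with period in $[2\pi a,2\pi b]$. Here different iterates of a prime orbit are counted separately.
\end{prop}

\begin{proof}
Take $\tau_*>b$ and $K$ as in \eqref{e:K}, and let $F_\eps$ be given by Proposition \ref{p:reduction}. For $k>K$, the set $P^{k/b}$ is empty, so these terms of the sum vanish. By Sard's theorem, we can choose regular values $a',b'$ of $F_0$ with $a<a'<b'<b$. We take them so close to $a$ and $b$ that they are good and that
\[
d(a'/k,b'/k)=d(a/k,b/k)\qquad\forall\,k\leq K.
\]

For $c\in\{a',b'\}$, let $Z^c_\eps:=\{F_\eps\leq c\}\cap\mathcal D$, and let $Y^c_\eps$ be its quotient by time shifts. For small $\eps$, the set $Z_\eps^c$ is compact and lies in the interior of $\mathcal D$, and $c$ is a regular value of $F_\eps|_{\mathcal D}$. The equivariant isotopy lemma gives
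\begin{equation}\label{e:isotopy}
\big(Y^{b'}_\eps,Y^{a'}_\eps\big)\cong\big(Y^{b'}_0,Y^{a'}_0\big).
\end{equation}

We first bound the homology of this pair from below. Let $\mathbb T$ be the circle acting on $Z$ by $z\mapsto e^{i\theta}z$. This action preserves $\Phi$ and commutes with time shifts. The sets $Z^c_0$ are compact manifolds with boundary, on which the product of the two circles acts smoothly. So $(Y^{b'}_0,Y^{a'}_0)$ is a finite $\mathbb T$-CW pair.

The class of $(q,z)$ is fixed by $\mathbb T$ exactly when $iz$ is tangent to its orbit under time shifts. This means that, for some $\lambda\in\R$,
\[
z_k=\lambda kz_k\qquad\forall\,k=1,\ldots,K,
\]
that is, exactly one $z_k$ is non-zero. For each $k$, the points with this property form, modulo time shifts, a copy of $P$ on which $\Phi=R/k$. Therefore
\[
(Y^c_0)^{\mathbb T}=\bigsqcup_{k=1}^KP^{k/c},
\]
and Lemma \ref{l:borel} yields
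\begin{equation}\label{e:lower}
\sum_{k\geq1}d(a/k,b/k)\leq\dim H_*\big(Y^{b'}_0,Y^{a'}_0\big).
\end{equation}

We now bound the same homology from above. For small $\eps$, Proposition \ref{p:reduction} shows that the critical circles of $F_\eps$ with values in $[a',b']$ give distinct periodic orbits with period in $[2\pi a,2\pi b]$. These orbits are non-degenerate, and hence so are the circles. By equivariant Morse theory \cite{Was}, the set $Z^{b'}_\eps$ is obtained from $Z^{a'}_\eps$, up to equivariant homotopy, by attaching one disc bundle $S^1\times_\Gamma\mathbb D^j$ for each circle. Here $j$ is the index of the circle and $\Gamma$ is its finite stabilizer.

After dividing by time shifts, such a bundle contributes
\[
H_*\big(\mathbb D^j/\Gamma,\partial\mathbb D^j/\Gamma\big)=H_*\big(\mathbb D^j,\partial\mathbb D^j\big)^\Gamma,
\]
which has dimension at most one. So the number of circles is at least $\dim H_*(Y^{b'}_\eps,Y^{a'}_\eps)$. Together with \eqref{e:isotopy} and \eqref{e:lower}, this proves the proposition.
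\end{proof}

\section{The Common Window: End of the Proof of Theorem \ref{t:E}}\label{s:window}

\subsection{The Limit Periods}
Suppose that Theorem \ref{t:E} fails. Then, for every $\nu\in\N$, there is $\eps_\nu\in(0,1/\nu)$ such that $\Sigma_{\eps_\nu}$ is $\nu$-non-degenerate and has fewer than $s$ prime orbits of period at most $\nu$. After passing to a subsequence, the number of these orbits is a constant
\begin{equation}\label{e:few}
m<s.
\end{equation}
Denote their periods by $2\pi\tau_{1,\nu},\ldots,2\pi\tau_{m,\nu}$.

By Yorke's theorem \cite{Yor}, a non-constant periodic orbit of an $L$-Lipschitz vector field on Euclidean space has period at least $2\pi/L$. We embed a compact neighborhood of $M$ into Euclidean space and extend $X_H$. It follows that the $\tau_{i,\nu}$ are bounded away from zero. After passing to a further subsequence, $\tau_{i,\nu}\to\tau_i\in(0,\infty]$. The set
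\[
\mathcal T:=\{j\tau_i\ |\ j\in\N,\ \tau_i<\infty\}
\]
has finitely many points in each bounded interval.

\begin{lem}\label{l:limit}
For all good $a<b$, we have
\begin{equation}\label{e:key}
\sum_{k\geq1}d(a/k,b/k)\leq\#\big\{(i,j)\ \big|\ a\leq j\tau_i\leq b\big\}.
\end{equation}
In particular, $d(a,b)=0$ if $[a,b]\cap\mathcal T=\varnothing$.
\end{lem}

\begin{proof}
For large $\nu$, Proposition \ref{p:window} applies to $\Sigma_{\eps_\nu}$. Every orbit that it provides is one of the $m$ prime orbits, or an iterate of one of them. So the left-hand side is at most the number of pairs $(i,j)$ with $j\tau_{i,\nu}\in[a,b]$. Only finitely many pairs can occur, independently of $\nu$. Since $[a,b]$ is closed, for large $\nu$ each such pair satisfies $j\tau_i\in[a,b]$.
\end{proof}

\subsection{The Proof of Theorem \ref{t:E}}
For $t\in\mathcal T$, choose good numbers $a<t<b$ with $[a,b]\cap\mathcal T=\{t\}$, and define
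\[
\mu(t):=d(a,b).
\]
By the last statement of Lemma \ref{l:limit} and the exact sequence of a triple, $\mu(t)$ does not depend on $a$ and $b$.

We move the regular values $\gamma_j$ slightly, without changing $s$, so that the numbers $1/\gamma_j$ are good and lie outside $\mathcal T$. Let $\mathcal T_0:=\mathcal T\cap(0,1/\gamma_0)$, which is a finite set. We subdivide each interval $[1/\gamma_j,1/\gamma_{j-1}]$ by good numbers outside $\mathcal T$, so that each piece contains at most one point of $\mathcal T$. The subadditivity of $d$ gives
\begin{equation}\label{e:smu}
s\leq\sum_{t\in\mathcal T_0}\mu(t).
\end{equation}
By \eqref{e:few} we have $s>0$, so $\mathcal T_0$ is not empty.

Choose $\delta>0$ such that
\begin{equation}\label{e:delta}
4\delta<\tau_i\quad\forall\,i,\qquad\qquad 4\delta<|t-t'|\quad\forall\,t\in\mathcal T_0,\ \forall\,t'\in\mathcal T\setminus\{t\}.
\end{equation}
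The linear flow $\theta\mapsto(\theta,\ldots,\theta)$ on the torus $\prod_{t\in\mathcal T_0}\R/t\Z$ returns arbitrarily close to the origin at arbitrarily large times. Hence there are $\theta>2\delta$ and positive integers $k_t$ with
\[
|\theta-k_tt|<\delta\qquad\forall\,t\in\mathcal T_0.
\]
The integers $k_t$ are pairwise distinct. Indeed, $k_t=k_{t'}$ implies $|t-t'|<2\delta$, and then $t=t'$ by \eqref{e:delta}.

Pick good numbers $a\in(\theta-2\delta,\theta-\delta)$ and $b\in(\theta+\delta,\theta+2\delta)$. For $t\in\mathcal T_0$, the interval $[a/k_t,b/k_t]$ contains $t$ in its interior and has length less than $4\delta$. By \eqref{e:delta}, it contains no other point of $\mathcal T$, so
\[
d(a/k_t,b/k_t)=\mu(t).
\]
Moreover, $b-a<4\delta<\tau_i$ for every $i$. So for each $i$ there is at most one $j$ with $j\tau_i\in[a,b]$. Combining \eqref{e:smu} and \eqref{e:key}, we obtain
\[
s\leq\sum_{t\in\mathcal T_0}d(a/k_t,b/k_t)\leq\sum_{k\geq1}d(a/k,b/k)\leq m.
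\]
This contradicts \eqref{e:few} and proves Theorem \ref{t:E}.\hfill\qed

\section{Examples with Few Periodic Orbits}\label{s:examples}

We prove Theorem \ref{t:D}. On $\C^n$, let $I_j:=\frac12|z_j|^2$ and $I:=I_1+\dots+I_n$. We write $e:=\frac12\eps^2$.

\subsection{Non-degenerate Levels with Exactly $n\,\SB(M)$ Orbits}
The construction follows Katok's idea \cite{Kat} of using an irrational subflow of a torus action. Let $f\colon M\to\R$ generate the circle action, with a $2\pi$-periodic flow $\varphi_f$. By Frankel's theorem \cite{Fra}, there are exactly $\SB(M)$ fixed points. Take $c>\max f$ and rationally independent numbers $b_1,\ldots,b_n>0$, and let
\[
H(q,z):=\frac{b_1I_1+\dots+b_nI_n}{c-f(q)}.
\]
The level $\{H=e\}$ is also the regular level $\{\sum_jb_jI_j+ef=ec\}$, and $z\neq0$ on it. Up to a time change, its flow is therefore
\[
(q,z)\longmapsto\big(\varphi_f^{et}(q),\ e^{ib_1t}z_1,\ldots,e^{ib_nt}z_n\big).
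\]

Suppose that $e$ is not a rational combination of the $b_j$, which excludes countably many values. Then a point is periodic exactly when $q$ is a fixed point and only one $z_j$ is non-zero. This gives $n\,\SB(M)$ prime orbits.

The periods of such an orbit are the positive multiples $T$ of $2\pi/b_j$. The eigenvalues of its return map are $\exp(\pm ib_lT)$ for $l\neq j$, and $\exp(\pm iewT)$, where $w$ runs over the weights of the action at $q$. The weights are non-zero integers, so no eigenvalue equals $1$. This proves part (i).

\subsection{Degenerate Levels with Fewer Short Orbits}
By a theorem of Takens \cite{Tak}, a closed connected manifold of dimension $r$ has a smooth function with at most $r+1$ critical points. Let $f$ be such a function on $M\times\C P^{n-1}$, so that it has at most $\dim M+2n-1$ critical points. Near $M\times0$, define
\[
H(q,z):=I+\exp(-1/I)\,f(q,[z]).
\]
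The second summand extends smoothly and is flat along $M\times0$. Hence $M\times0$ is a Morse--Bott minimum.

The Hamiltonian is invariant under the Hopf action, so its flow preserves $I$. On $\{I=c\}$, the flow descends to $M\times\C P^{n-1}$. There it is the Hamiltonian flow of $\exp(-1/c)f$ for the reduced symplectic form, whose second factor is proportional to $c$. The reduced vector field thus has $C^1$-norm $O(c^{-1}\exp(-1/c))$, which tends to zero with $c$.

Fix $T_0$. By Yorke's theorem, for small $c$ the reduced flow has no non-constant orbit of period at most $T_0$. So every orbit of $H$ with low energy and period at most $T_0$ is a Hopf circle over a critical point $p$ of $f$. For each such $p$, the equation $c+\exp(-1/c)f(p)=e$ has a unique small solution $c$. Hence each critical point gives at most one prime orbit on $\{H=e\}$. This proves part (ii).\hfill\qed

\end{document}
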